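\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\mathrm{N}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Fourth moments and Kakeya--Nikodym norms]{Fourth moments and Kakeya--Nikodym norms of Maass forms on $\mathrm{SL}(2,\mathbb{C})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\psi$ be an $L^2$-normalized Hecke--Maass form with spectral parameter $\lambda$ on a compact arithmetic congruence hyperbolic 3-manifold. At the critical exponent, Sogge's local bound is $\|\psi\|_4\ll\lambda^{1/4}$, and the expected bound is $\lambda^\epsilon$. We prove the expected bound in mean over every spectral window of bounded length. Thus almost all forms have essentially optimal $L^p$-norms throughout the range $2\le p\le4$. The proof combines decoupling with a sharp pointwise fourth moment estimate for microlocal lifts, which comes from a theta series.

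For every individual form, we show that the microlocal lift is $O(\lambda^{1/2+\epsilon})$, the square root of the local bound. We also show that the Kakeya--Nikodym norm is $O(\lambda^{-1/4})$, where the previous exponent was $-1/20$. This halves Sogge's exponents for $2<p\le10/3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider an $L^2$-normalized Laplace eigenfunction $\psi$ of large frequency $\lambda$ on a closed Riemannian 3-manifold. Sogge \cite{So} proved that
\begin{equation}\label{sogge}
\|\psi\|_p\ll\lambda^{\delta(p)},\qquad
\delta(p)=\begin{cases}\frac12-\frac1p&\text{ for }2\le p\le4,\\ 1-\frac3p&\text{ for }4\le p\le\infty.\end{cases}
\end{equation}
On the round sphere, Gaussian beams attain the first bound and zonal harmonics the second. The critical exponent $p=4$ detects both kinds of concentration. In negative curvature \eqref{sogge} can be improved by powers of $\log\lambda$; see \cite{Be,BS19}.

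Much more is expected of Hecke--Maass forms on arithmetic manifolds. On surfaces, Iwaniec and Sarnak \cite{IS} saved a power of $\lambda$ for $p=\infty$ and conjectured that all $L^p$-norms are $O(\lambda^\epsilon)$. Power savings on compact arithmetic surfaces were obtained by Marshall \cite{Ma} for $p=4$, and by Hou and Huang \cite{HH} at the critical exponent $p=6$. On the modular surface, Ki \cite{Ki} proved the conjecture for $p=4$ using the Fourier expansion, and Zhu \cite{Zh} obtained an asymptotic formula. In dimension three the sup-norm can grow like a power of $\lambda$ \cite{RS}, but one still expects
\begin{equation}\label{conj}
\|\psi\|_p\ll_\epsilon\lambda^\epsilon\qquad\text{for }2\le p\le4.
\end{equation}
Hou \cite{Ho} took the first step towards \eqref{conj} by saving a small power for $2<p<4$. His exponents were improved in \cite{GWX,LX,Qi}. In all of these works the saving vanishes at $p=4$.

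From now on $X=\Gamma\backslash\mathbb H^3$ is a compact congruence manifold, attached to a quaternion division algebra over an arbitrary number field with one complex place. We fix an orthonormal basis $\{\psi_j\}$ of Hecke--Maass forms, with $\Delta\psi_j+(1+\lambda_j^2)\psi_j=0$. Precise definitions are in Section \ref{s:notation}.

\subsection{Fourth moments}
Our main result is \eqref{conj} on average over short windows.

\begin{theorem}\label{t:L4}
For all $\lambda\ge2$ and $\epsilon>0$,
\[
\sum_{|\lambda_j-\lambda|\le1}\|\psi_j\|_4^4\ll\lambda^{2+\epsilon}.
\]
The implied constant depends only on $X$ and $\epsilon$.
\end{theorem}

For large $\lambda$ the sum has $\asymp\lambda^2$ terms \cite{Be}, each of which is $\gg1$. The exponent is therefore optimal. The local bound \eqref{sogge} gives $\lambda^3$.

\begin{corollary}
For any $\delta>0$, all but $O_\epsilon(\lambda^{2-4\delta+\epsilon})$ of the forms with $|\lambda_j-\lambda|\le1$ satisfy $\|\psi_j\|_4\le\lambda^\delta$. In particular, \eqref{conj} holds along a subsequence of density one.
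\end{corollary}

Theorem \ref{t:L4} rests on a pointwise estimate on $\Gamma\backslash G$, where $G=\mathrm{PGL}(2,\C)=\mathrm{PSL}(2,\C)$. To a profile $F\in C_c^\infty(\C)$ we attach in Section \ref{s:lifts} a microlocal lift $\psi_j^F\in C^\infty(\Gamma\backslash G)$, with $\|\psi_j^F\|_2\asymp\|F\|_2$. Its value at $g$ measures the component of $\psi_j$ along a beam of width $\lambda^{-1/2}$ around the geodesic determined by $g$.

\begin{theorem}\label{t:lift}
For every $\epsilon>0$ there is an integer $k$ with the following property. If $F$ is supported in a fixed disc, then uniformly in $g\in G$,
\[
\sum_{|\lambda_j-\lambda|\le1}|\psi_j^F(g)|^4\ll\lambda^{2+\epsilon}\|F\|_{C^k}^4.
\]
In particular, every Hecke--Maass form with spectral parameter $\lambda$ satisfies $\|\psi^F\|_\infty\ll_{F,\epsilon}\lambda^{1/2+\epsilon}$.
\end{theorem}

Integrating over $g$ shows that the exponent $2$ is again optimal. The local bound for $\|\psi^F\|_\infty$ is $\lambda$.

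\subsection{Kakeya--Nikodym norms}
Write $\cT_\rho(\ell)$ for the $\rho$-neighborhood of a geodesic segment $\ell$ of length one. The Kakeya--Nikodym norm of $\psi$ is the supremum over $\ell$ of $\|\psi\|_{L^2(\cT_\rho(\ell))}$ with $\rho=\lambda^{-1/2}$. It controls the subcritical $L^p$-norms \cite{BS17}. Hou \cite[Theorem 1.2]{Ho} proved that it is $O(\lambda^{-1/20+\epsilon})$, and this is the arithmetic input for 3-manifolds in \cite{GWX,LX,Qi}.

\begin{theorem}\label{t:KN}
Let $\psi$ be an $L^2$-normalized Hecke--Maass form on $X$ with spectral parameter $\lambda\ge2$. For every unit geodesic segment $\ell$ and every $\lambda^{-1/2}\le\rho\le1$,
\[
\|\psi\|_{L^2(\cT_\rho(\ell))}\ll_X\rho^{1/2}.
\]
In particular, the Kakeya--Nikodym norm of $\psi$ is $O(\lambda^{-1/4})$.
\end{theorem}

Up to $\lambda^\epsilon$, this is the bound that \eqref{conj} would give through H\"older's inequality. Qian \cite[Theorem 1.1]{Qi} showed that on any closed 3-manifold
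\[
\|\psi\|_{10/3}\ll_\epsilon\lambda^\epsilon\Big(\lambda^{1/2}\sup_\ell\|\psi\|_{L^2(\cT_{\lambda^{-1/2}}(\ell))}\Big)^{2/5}.
\]
We insert Theorem \ref{t:KN} and interpolate with $p=2$ and $p=4$.

\begin{corollary}
Every $L^2$-normalized Hecke--Maass form on $X$ satisfies
\[
\|\psi\|_p\ll_\epsilon\begin{cases}\lambda^{\delta(p)/2+\epsilon}&\text{ for }2\le p\le10/3,\\ \lambda^{1-3/p+\epsilon}&\text{ for }10/3\le p\le4.\end{cases}
\]
\end{corollary}

At $p=10/3$ our exponent is $1/10$. The local exponent is $1/5$, and the exponent in \cite{Qi} is $9/50$.

All of these results are unconditional. They fall short of the full conjectures in two ways: we do not prove \eqref{conj} for every form, and the expected size of the Kakeya--Nikodym norm is $\lambda^{-1/2+\epsilon}$.

\subsection{Outline of the proofs}
The first step, in Section \ref{s:dec}, bounds $\|\psi\|_4$ by the $L^4$-norms of its microlocal lifts, with a loss of only $\lambda^\epsilon$. It uses no arithmetic. We derive it from the decoupling theorem of Bourgain and Demeter \cite{BD} by induction on scales. Such inductions underlie the variable coefficient inequalities of \cite{BHS,ILX}. Here the action of $G$ makes the argument short.

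The second step is Theorem \ref{t:lift}. Put a test function $\phi$ into the pretrace formula twisted by the Hecke operator $T_n$. As $n$ varies, the geometric sides are the Fourier coefficients of a theta series $\Theta$, and $\|\Theta\|_2^2$ dominates a fourth moment. This idea is due to Khayutin and Steiner \cite{KS} and Khayutin, Nelson and Steiner \cite{KNS}, who work over $\mathbb Q$. A related Rankin--Selberg argument for large $K$-types on $\SL(2,\C)$ appears in \cite{BHMM}.

We take $\phi$ concentrated within $\lambda^{-1/2}$ of the diagonal torus. Section \ref{s:osc} shows that, on a whole Siegel domain, $\Theta$ then involves only matrices with
\[
|a|,|d|\lesssim\lambda^{1/2},\qquad |b|,|c|\lesssim1.
\]
The norm of $\Theta$ is thus controlled by the number of pairs of such matrices with equal determinant. By the divisor bound, this number is essentially the size of the diagonal (Section \ref{s:count}). No cancellation between matrices is needed. The two steps are combined in Section \ref{s:moment}.

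Section \ref{s:KN} proves Theorem \ref{t:KN}. A geodesic at distance $\theta$ from $\ell$ in phase space spends time $O(\rho/\theta)$ in $\cT_\rho(\ell)$. We show by amplification that the microlocal lift has mass $O(\theta^{4/3-\epsilon})$ on these geodesics, and sum over $\theta$. Mass bounds of this type go back to Bourgain and Lindenstrauss \cite{BL}. Microlocal Kakeya--Nikodym estimates were obtained by amplification on surfaces in \cite{HH}.

\section{Notation}\label{s:notation}
Implied constants may depend on $X$, on $\epsilon$, and on data described as fixed. The value of $\epsilon$ may change from line to line. The theorems are trivial for bounded $\lambda$, so we assume that $\lambda$ is large, and we put
\[
r=\lambda^{-1/2}.
\]

\subsection{Quaternion algebras and Lie groups}
Let $E\subset\C$ be a number field with exactly one complex place, given by the inclusion, and let $\cO$ be its ring of integers. Let $B$ be a quaternion division algebra over $E$, ramified at all real places, with a maximal order $\cO_B$. We fix an embedding $B\subset M_2(\C)$, so that the reduced norm is $\det$. For $\gamma\in B$, let $|\gamma|_\R$ be the maximum of $(\det\gamma)_v^{1/2}$ over the real places $v$, or $0$ if there are none.

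Let $K=\mathrm{PU}(2)$, so that $\mathbb H^3=G/K$ with origin $o$. Put $a(t)=\mathrm{diag}(e^{t/2},e^{-t/2})$. The Haar measure on $G$ is the product of the hyperbolic volume and the probability measure on $K$.

\subsection{Hecke operators}
Fix a nonzero ideal $\fq$ divisible by $4$ and by the primes that ramify in $B$. Let $\mathcal N$ be the set of $n\in1+\fq$ that are positive at all real places, and let $\cI$ be the set of ideals they generate. By Dirichlet's unit theorem, each $\fn\in\cI$ has a generator $n\in\mathcal N$ with $n_v\asymp1$ at the real places and $|n|^2\asymp\Nm\fn$. We call such a generator \emph{balanced}.

Let $U_0=\cO^\times\cap(1+\fq)$, and let $\mathcal U$ be a set of representatives for the finite group $(U_0\cap\mathcal N)/U_0^2$. For $n\in\mathcal N$ put
\[
\cO_B(n)=\{\gamma\in1+\fq\cO_B:\det\gamma=n\}.
\]
The set $\bigsqcup_{\mu\in\mathcal U}\cO_B(\mu n)$ injects into $G$. Its image depends only on $\fn=n\cO$, and we denote it by $\Gamma_\fn$. We let $\Gamma=\Gamma_\cO$, assume that $\fq$ is chosen so that $\Gamma$ is torsion-free, and put $X=\Gamma\backslash\mathbb H^3$.

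The Hecke operators
\[
T_\fn f(g)=(\Nm\fn)^{-1/2}\sum_{\gamma\in\Gamma\backslash\Gamma_\fn}f(\gamma g),\qquad\fn\in\cI,
\]
are self-adjoint on $L^2(\Gamma\backslash G)$. They commute with each other and with $G$, and they are multiplicative on coprime ideals. For primes $\fp\in\cI$,
\begin{equation}\label{hecke}
T_\fp^2=T_{\fp^2}+1,\qquad T_{\fp^2}^2=T_{\fp^4}+T_{\fp^2}+1.
\end{equation}

\subsection{Hecke--Maass forms}
A Hecke--Maass form is a joint eigenfunction on $X$ of $\Delta$ and the $T_\fn$. Thus, as in \cite{IS}, we include the operators of non-square determinant, whereas \cite{Ho} works with the group of norm one.

The orthogonal complement of the constants in $L^2(\Gamma\backslash G)$ is a direct sum of irreducible representations $\pi$ of $G$ on which $T_\fn$ acts by real scalars $\tau_\pi(\fn)$. We arrange that each nonconstant $\psi_j$ generates one of the summands, $\pi_j$. By strong approximation and the Jacquet--Langlands correspondence \cite{JL}, the $\tau_\pi(\fn)$ are Hecke eigenvalues of a cuspidal representation $\Pi$ of $\mathrm{GL}_2$ over $E$. It has bounded level, central character of finite order, weight two at the real places, and component $\pi$ at the complex place. Let $C(\pi)$ be its analytic conductor.

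\begin{lemma}\label{l:RS}
Fix a nonzero $V\ge0$ in $C_c^\infty((1,2))$. The limit
\[
\kappa(\pi,\pi')=\lim_{N\to\infty}\frac1N\sum_{\fn\in\cI}V(\Nm\fn/N)\tau_\pi(\fn)\tau_{\pi'}(\fn)
\]
exists and is nonnegative. Moreover $\kappa(\pi,\pi)\gg C(\pi)^{-\epsilon}$, and $\sum_{\Nm\fn\le N}\tau_\pi(\fn)^2\ll C(\pi)^{O(1)}N$.
\end{lemma}

\begin{proof}
This is standard Rankin--Selberg theory. Detect the condition $\fn\in\cI$ by narrow ray class characters $\chi$ modulo $\fq$. This leads to the series
\[
L^{(\fq)}(s,\Pi\times\widetilde\Pi'\otimes\chi)\big/L^{(\fq)}(2s,\omega_\Pi\bar\omega_{\Pi'}\chi^2).
\]
Since the central characters have finite order, the only possible pole in $\operatorname{Re}s>1/2$ is a simple pole at $s=1$. It occurs exactly when $\Pi'\simeq\Pi\otimes\chi$. The residue is then positive and $\asymp L(1,\mathrm{Ad}\,\Pi)$, which is $C(\pi)^{o(1)}$; see \cite{HL} and \cite[\S2.2]{MV}. A contour shift and the convexity bound give all the assertions.
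\end{proof}

\section{Microlocal lifts}\label{s:lifts}
Throughout, $|\lambda_j-\lambda|\le1$. We realize $\pi_j$ on $L^2(\mathbb P^1(\C))$, with the round probability measure, by
\begin{equation}\label{model}
\pi_j(g)v(z)=J(g,z)^{1+i\lambda_j}\,v\Big(\frac{az+c}{bz+d}\Big),\qquad
J(g,z)=\frac{|\det g|(1+|z|^2)}{|az+c|^2+|bz+d|^2},\qquad g=\begin{pmatrix}a&b\\c&d\end{pmatrix}.
\end{equation}
The group $K$ acts by rotations. Let $v\mapsto\psi_j[v]$ be the isometric $G$-embedding into $L^2(\Gamma\backslash G)$ with $\psi_j[1]=\psi_j$. For each $g$, the functional $v\mapsto\psi_j[v](g)$ is a distribution on $\mathbb P^1(\C)$. For $F\in C_c^\infty(\C)$ we define
\[
v_F(z)=r^{-1}F(z/r),\qquad\psi_j^F=\psi_j[v_F].
\]
The $v_F$ are microlocalized vectors of the kind used in \cite{NV}.

We use the following coordinates near the diagonal torus of $G$:
\[
\iota(u,\xi,\zeta)=\begin{pmatrix}u&r\xi\\r\zeta&1\end{pmatrix},\qquad(u,\xi,\zeta)\in\C^\times\times\C^2.
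\]
A function is \emph{uniformly smooth} if each of its derivatives is bounded independently of $\lambda$ and $j$.

\begin{lemma}\label{l:action}
Let $F$ be supported in a fixed disc, and let $(u,\xi,\zeta)$ lie in a fixed compact subset of $\C^\times\times\C^2$. Then
\[
\pi_j(\iota(u,\xi,\zeta))v_F=|u|^{i\lambda}v_{F'},\qquad F'(w)=\beta(u,\xi,\zeta,w)\,F\Big(\frac{uw+\zeta}{1+r^2\xi w}\Big),
\]
where $F'$ is supported in a fixed disc, on which $\beta$ is uniformly smooth.
\end{lemma}

\begin{proof}
For bounded $w$ we have
\[
J(\iota(u,\xi,\zeta),rw)=\frac{|u-r^2\xi\zeta|\,(1+r^2|w|^2)}{r^2|uw+\zeta|^2+|1+r^2\xi w|^2}=|u|\exp(r^2\beta_0),
\]
with $\beta_0$ real and uniformly smooth. Now use \eqref{model} and $\lambda r^2=1$.
\end{proof}

We often reduce to a countable family of profiles. Fix a large $C_0$, and a smooth cutoff $\chi$ that equals $1$ on $|w|\le C_0$ and is supported in $|w|<2C_0$. For $m\in\mathbb Z[i]$ put $F_m(w)=\chi(w)\exp(\pi i\operatorname{Re}(\bar mw)/2C_0)$. By Fourier series, any $F$ supported in $|w|\le C_0$ satisfies
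\begin{equation}\label{fourier}
F=\sum_m\widehat F(m)F_m,\qquad\widehat F(m)\ll_k(1+|m|)^{-k}\|F\|_{C^k}.
\end{equation}

We call $\phi\in C_c^\infty(G)$ \emph{admissible} if it vanishes outside the image of $\iota$ and
\[
\phi(\iota(u,\xi,\zeta))=\lambda^2|u|^{-i\lambda}\varphi(u,\xi,\zeta),
\]
with $\varphi$ supported in a fixed compact subset of $\C^\times\times\C^2$. We then write $\|\phi\|_{(k)}=\|\varphi\|_{C^k}$. Let $\phi^*(g)=\overline{\phi(g^{-1})}$. Let $\mathcal C$ be the Casimir operator, normalized to act on $\pi_j$ by $1+\lambda_j^2$.

\begin{lemma}\label{l:adm}
If $\eta$ is admissible, so are $\eta*\eta^*$ and $\mathcal C\eta$, and
\[
\|\eta*\eta^*\|_{(k)}\ll_k\|\eta\|_{(k)}^2,\qquad\|\mathcal C\eta\|_{(k)}\ll_k\lambda^2\|\eta\|_{(k+2)}.
\]
\end{lemma}

\begin{proof}
Haar measure is a constant multiple of $\lambda^{-2}|u-r^2\xi\zeta|^{-4}\,du\,d\xi\,d\zeta$. We have $\iota(u,\xi,\zeta)^{-1}=\iota(1/u,-\xi/u,-\zeta/u)$, and $\iota(u,\xi,\zeta)\iota(u',\xi',\zeta')=\iota(u'',\xi'',\zeta'')$ with
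\[
(u'',\xi'',\zeta'')=(1+r^2\zeta\xi')^{-1}\,(uu'+r^2\xi\zeta',\ u\xi'+\xi,\ \zeta u'+\zeta').
\]
These maps are uniformly smooth on compact sets, and so is $|u''/uu'|^{i\lambda}$. This proves the first assertion. For the second, invariant vector fields have fixed smooth coefficients in the coordinates $(u,r\xi,r\zeta)$. Each therefore costs one derivative of $\varphi$ and a factor $O(\lambda)$.
\end{proof}

\section{Reduction to geodesic beams}\label{s:dec}
In this section $\psi=\psi_j$, and the Hecke operators play no role.

\begin{proposition}\label{p:dec}
For every $\epsilon>0$ and $k\ge2$,
\[
\|\psi\|_4\ll_{\epsilon,k}\lambda^\epsilon\sup_F\|\psi^F\|_4,
\]
where $F$ runs over the smooth functions supported in the unit disc with $\|F\|_{C^k}\le1$.
\end{proposition}

We use the following form of \cite[Theorem 1.1]{BD}, obtained from the $\ell^2$ inequality by Cauchy--Schwarz. Take a fixed elliptic paraboloid in $\R^3$, and discs of radius $O(1/R)$ with $1/R$-separated centers in a fixed bounded subset of $\R^2$. If $\widehat f_i$ is supported in the $O(R^{-2})$-neighborhood of the part of the paraboloid above the $i$-th disc, then
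\begin{equation}\label{BD}
\Big\|\sum_if_i\Big\|_{L^4(\R^3)}^4\ll_\epsilon R^{2+\epsilon}\sum_i\|f_i\|_{L^4(\R^3)}^4.
\end{equation}

Put $D_\delta F(z)=F(z/\delta)$ and $M(\delta)=\sup_F\|\psi[D_\delta F]\|_4$, with $F$ as in the proposition. A function on $\mathbb P^1(\C)$ is a \emph{$\delta$-bump} if it is supported in a cap of radius $O(\delta)$ and its derivatives of order $l\le k$ are $O(\delta^{-l})$. By a partition of unity and the action of $K$, every $\delta$-bump $v$ satisfies $\|\psi[v]\|_4\ll M(\delta)$. Hence, for $\delta'\le\delta\le1$,
\begin{equation}\label{trivialM}
\|\psi\|_4\ll\delta^{-2}M(\delta),\qquad M(\delta)\ll(\delta/\delta')^2M(\delta').
\end{equation}

\begin{lemma}\label{l:step}
If $R$ is large and $R^4r\le\delta\le R^{-4}$, then $M(\delta)\ll_{\epsilon,k}R^{1+\epsilon}M(\delta/R)$.
\end{lemma}

\begin{proof}
For $(x,s)\in\C\times\R$ let $e_{x,s}(w)=\exp\big(2i(s|w|^2+\operatorname{Re}x\bar w)\big)$. We first show that multiplication by $e_{x,s}$ is nearly undone by an element of $G$.

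Suppose that $|(x,s)|\le R^3$. Put
\[
\hbar=\frac1{\lambda_j\delta^2}\ll R^{-8},\qquad g_{x,s}=\begin{pmatrix}e^{\hbar s}&0\\\hbar\delta x&1\end{pmatrix},\qquad w'=e^{\hbar s}w+\hbar x.
\]
In \eqref{model}, the element $g_{x,s}$ sends $\delta w$ to $\delta w'$. For bounded $w$,
\begin{align*}
\lambda_j\big(\log J(g_{x,s},\delta w)-\hbar s\big)&=\lambda_j\log\frac{1+\delta^2|w|^2}{1+\delta^2|w'|^2}\\
&=-2(s|w|^2+\operatorname{Re}x\bar w)+O(\hbar R^6+\delta^2R^3).
\end{align*}
The error is $O(R^{-2})$, as are its $w$-derivatives. The same holds for $J(g_{x,s},\delta w)-1$ and for $e_{x,s}(w')/e_{x,s}(w)-1$. Right translation preserves $L^4$-norms. So for any $F$ supported in the unit disc,
\begin{equation}\label{undo}
\|\psi[D_\delta(e_{x,s}F)]\|_4=\|\psi[D_\delta F_{x,s}]\|_4,\qquad F_{x,s}(w)=\beta(w)F(w'),
\end{equation}
where $\|\beta-1\|_{C^k}\ll R^{-2}$. The affine map $w\mapsto w'$ is within $O(R^{-5})$ of the identity.

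Now let $\|F\|_{C^k}\le1$. The derivatives of $F_{x,s}-F$ of order less than $k$ are $O(R^{-2})$, and those of order $k$ are $O(1)=O(R^{k-2})$. Thus $D_\delta(F_{x,s}-F)$ is $R^{-2}$ times a sum of $O(R^2)$ bumps of scale $\delta/R$. By \eqref{undo},
\begin{equation}\label{compare}
\|\psi[D_\delta F]\|_4\le\|\psi[D_\delta(e_{x,s}F)]\|_4+O(M(\delta/R)).
\end{equation}

Write $F=\sum_iF^{(i)}$, using a smooth partition of unity at scale $1/R$ with $O(R^2)$ terms, and set
\[
f_i(g;x,s)=\psi[D_\delta(e_{x,s}F^{(i)})](g).
\]
If $|(x,s)|\le R^3$, then $D_\delta F^{(i)}_{x,s}$ is a $\delta/R$-bump, so $\|f_i(\cdot\,;x,s)\|_4\ll M(\delta/R)$ by \eqref{undo}. For larger $(x,s)$ we trivially have $\|f_i(\cdot\,;x,s)\|_4\ll|(x,s)|^kM(\delta/R)$.

Fix a Schwartz function $\varpi$ on $\C\times\R$ with compactly supported Fourier transform and $|\varpi|\ge1$ on the unit ball. Put $\varpi_R=\varpi(\cdot/R^2)$. For fixed $g$, the function $f_i(g;\cdot)$ is the Fourier transform of a distribution supported on $\{(2w,2|w|^2):w\in\operatorname{supp}F^{(i)}\}$. We may therefore apply \eqref{BD} to the functions $\varpi_Rf_i(g;\cdot)$. Integrating over $g\in\Gamma\backslash G$ gives
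\[
\int_{|(x,s)|\le R^2}\|\psi[D_\delta(e_{x,s}F)]\|_4^4\,dx\,ds\ll R^{2+\epsilon}\cdot R^2\cdot R^6M(\delta/R)^4.
\]
Here the range $|(x,s)|>R^3$ on the right of \eqref{BD} is absorbed by the decay of $\varpi_R$. The domain on the left has volume $\asymp R^6$. Hence the integrand is $\ll R^{4+\epsilon}M(\delta/R)^4$ at some point, and \eqref{compare} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:dec}]
Fix a large integer $I$ and define $R$ by $r=R^{-I}$. By \eqref{trivialM} and $I-8$ applications of Lemma \ref{l:step},
\[
\|\psi\|_4\ll R^8M(R^{-4})\ll_I R^8r^{-1-\epsilon}M(R^4r)\ll R^{16}r^{-1-\epsilon}M(r).
\]
We have $r^{-1}M(r)=\sup_F\|\psi^F\|_4$ and $R^{16}=\lambda^{8/I}$. It remains to take $I>8/\epsilon$.
\end{proof}

\section{Estimates of oscillatory integrals}\label{s:osc}
Put $e(z)=\exp(2\pi i(z+\bar z))$, $\mathbf n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $\mathbf m(y)=\mathrm{diag}(y,y^{-1})$. Let $\omega$ be the Weil representation of $\SL(2,\C)$ on the Schwartz space of $(M_2(\C),\det)$; see \cite[\S1]{JL}. It satisfies
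\[
\omega(\mathbf n(x))\Phi(\gamma)=e(x\det\gamma)\Phi(\gamma),\qquad\omega(\mathbf m(y))\Phi(\gamma)=|y|^4\Phi(y\gamma).
\]
The Weyl element acts by the Fourier transform, and $\omega$ commutes with the orthogonal group of $\det$.

Fix $\chi_0\in C_c^\infty(\C^\times)$. For admissible $\phi$ define
\begin{equation}\label{Phi0}
\Phi_0(\gamma)=\lambda^{-2}\chi_0(\det\gamma/\lambda)\,\phi(\gamma),\qquad\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in M_2(\C).
\end{equation}

\begin{proposition}\label{p:osc}
Fix a compact set $\Omega_0\subset\SL(2,\C)$ and $A>0$. Suppose that $\|\phi\|_{(k)}\le1$, with $k$ sufficiently large in terms of $A$. Then
\begin{align}
\omega(h)\Phi_0(\gamma)&\ll\lambda\,\big(1+r|a|+r|d|+|b|+|c|\big)^{-A}\qquad(h\in\Omega_0),\label{pointwise}\\
\int_{\Omega_0}|\omega(h)\Phi_0(\gamma)|^2\,dh&\ll\frac{\lambda}{|a|^2+|d|^2}.\label{meansquare}
\end{align}
If $\int_G\phi=0$, then $\omega(h)\Phi_0(0)=0$ for every $h\in\SL(2,\C)$.
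\end{proposition}

\begin{proof}
The image of $\gamma$ in $G$ is $\iota(a/d,b/rd,c/rd)$. Hence
\[
\Phi_0(\gamma)=|d/a|^{i\lambda}\,\Psi(ra,rd,b,c),
\]
where $\Psi$ is bounded in $C^k$ and supported in a fixed compact subset of $(\C^\times)^2\times\C^2$. Expanding in a Fourier series in $(b,c)$, we may assume that $\Psi$ is a product $\Psi_1(ra,rd)\Psi_2(b,c)$.

The representation $\omega$ is the tensor product of the Weil representations $\omega_1,\omega_2$ of the forms $ad$ and $-bc$. For $h\in\Omega_0$, the Schwartz seminorms of $\omega_2(h)\Psi_2$ are controlled by those of $\Psi_2$. It therefore suffices to study
\[
\Phi(a,d)=|d/a|^{i\lambda}\Psi_1(ra,rd),\qquad\Phi_h=\omega_1(h)\Phi.
\]
Interchanging $a$ and $d$ commutes with $\omega_1$ and preserves the shape of $\Phi$, up to the sign of $\lambda$. So each estimate below also holds with $a$ and $d$ interchanged.

The partial Fourier transform $\widetilde\Phi(a,\nu)=\int_\C\Phi(a,z)e(z\nu)\,dz$ turns $\omega_1(h)$ into the substitution $(a,\nu)\mapsto(a,\nu)h$; see \cite[Proposition 1.6]{JL}. We have
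\[
|\widetilde\Phi(a,\nu)|=\lambda\,\Big|\int_\C|z|^{i\lambda}\,\Psi_1(ra,z)\,e(z\nu/r)\,dz\Big|.
\]
The real Hessian of $\log|z|$ has determinant $-|z|^{-4}$. By stationary phase \cite[Ch.~VIII]{St}, the integral is $O(\lambda^{-1})$ uniformly in $\nu$. When $r|\nu|$ is large, integration by parts gives rapid decay. Consequently, for $h$ in any fixed compact set,
\[
\widetilde{\Phi_h}(a,\nu)\ll(1+r|a|+r|\nu|)^{-A-3}.
\]
Fourier inversion gives $\Phi_h(a,d)\ll\lambda(1+r|a|)^{-A}$, and \eqref{pointwise} follows by symmetry. Plancherel's formula gives
\begin{equation}\label{slice}
\int_\C|\Phi_h(a,z)|^2\,dz\ll\lambda\qquad\text{for every }a.
\end{equation}

To prove \eqref{meansquare}, let $y$ range over the annulus $\mathcal A=\{1\le|y|\le2\}$, and put $\Phi^y(a,d)=|y|^{2i\lambda}\Phi(ya,d/y)$. This function and its $y$-derivatives have the same shape as $\Phi$. Apply \eqref{slice} to the derivatives of order at most two, and use Sobolev's inequality in $y$. We obtain
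\[
\int_\C\sup_{y\in\mathcal A}|(\Phi^y)_h(a,z)|^2\,dz\ll\lambda.
\]
The substitution $(a,d)\mapsto(ya,d/y)$ commutes with $\omega_1$, so $|\Phi_{\mathbf m(y)h}(a,d)|=|y|^2|(\Phi^y)_h(a,y^2d)|$. Changing variables to $z=y^2d$ yields
\[
\int_{\mathcal A}|\Phi_{\mathbf m(y)h}(a,d)|^2\,dy\ll\lambda|d|^{-2}.
\]
Integrate this over $h\in\mathbf m(\mathcal A)^{-1}\Omega_0$. Invariance of Haar measure gives $\int_{\Omega_0}|\Phi_h(a,d)|^2dh\ll\lambda|d|^{-2}$, and \eqref{meansquare} follows by symmetry.

Finally, consider the double covering $\mathrm{GL}(2,\C)\to\C^\times\times G$ given by the determinant and the projection. Under it, Lebesgue measure is the product of a measure on $\C^\times$ and Haar measure on $G$. If $\int\phi=0$, it follows that $\int\Phi_0(\gamma)e(x\det\gamma)\,d\gamma=0$ for all $x$. Thus $\omega(h)\Phi_0(0)$ vanishes on the open Bruhat cell, and hence everywhere.
\end{proof}

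\section{Estimates of Hecke returns}\label{s:count}
Fix a lattice $\Lambda\subset B$, and let $g$ lie in a fixed compact subset of $G$. For $\gamma\in B$ write $g^{-1}\gamma g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. Given $1\le D,Z\le Y$, put
\[
\Lambda(Y,D,Z)=\{\gamma\in\Lambda:\ |a|,|d|\le Y,\ \ |b|,|c|\le D,\ \ |\gamma|_\R\le Z\}.
\]
We use the divisor bound in the following form. In a fixed fractional ideal of a fixed number field, an equation $xy=m\neq0$ has $O(Y^\epsilon)$ solutions $(x,y)$ whose conjugates are all $O(Y)$.

\begin{proposition}\label{p:count}
The following estimates hold uniformly in $g$.
\begin{enumerate}
\item[(a)] $\#\Lambda(Y,D,Z)\ll Y^4D^4Z^{O(1)}$.
\item[(b)] For fixed $\mu\in\cO^\times$, the number of $\gamma\in\Lambda(Y,D,Z)$ with $\det\gamma=\mu l^2$ for some $l\in\cO$ is $\ll Y^{2+\epsilon}D^4Z^{O(1)}$.
\item[(c)] The number of pairs $\gamma,\gamma'\in\Lambda(Y,Z,Z)$ with $\det\gamma=\det\gamma'$ is $\ll Y^{4+\epsilon}Z^{O(1)}$.
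\end{enumerate}
\end{proposition}

\begin{proof}
Write $\gamma=t+\alpha$ with $t\in E$ and $\alpha$ of trace zero. Then
\[
g^{-1}\alpha g=\begin{pmatrix}s&b\\c&-s\end{pmatrix},\qquad\det\gamma=t^2+\det\alpha,\qquad\det\alpha=-s^2-bc,
\]
with $|s|,|t|\le Y$. Both $t$ and $\alpha$ lie in fixed lattices. A unit ball in $E\otimes_{\mathbb Q}\R$ or $B\otimes_{\mathbb Q}\R$ contains $O(1)$ points of these lattices, even after conjugation by $g$. So there are $\ll Y^2Z^{O(1)}$ choices for $t$, and $\ll Y^2D^4Z^{O(1)}$ choices for $\alpha$. This proves (a).

In (b), the elements with $\alpha=0$ contribute $\ll Y^2Z^{O(1)}$. If $\alpha\ne0$, then $\det\alpha\neq0$ because $B$ is a division algebra. The equation
\[
(t-l\sqrt\mu)(t+l\sqrt\mu)=-\det\alpha
\]
then has $O(Y^\epsilon)$ solutions, by the divisor bound in $E(\sqrt\mu)$.

In (c), the condition is $(t-t')(t+t')=\det\alpha'-\det\alpha$. When the right side is nonzero, each of the $\ll Y^4Z^{O(1)}$ pairs $(\alpha,\alpha')$ admits $O(Y^\epsilon)$ pairs $(t,t')$. When it vanishes, we have $t'=\pm t$ and $|s^2-s'^2|\le2Z^2$. Thus $s'=\pm s+O(Z)$, and each of the $\ll Y^4Z^{O(1)}$ elements $\gamma$ admits $\ll Z^{O(1)}$ elements $\gamma'$.
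\end{proof}

\section{Bounds for fourth moments}\label{s:moment}
Fix $g$ in a compact set containing a fundamental domain for $\Gamma\backslash G$. Let $\eta$ be admissible with $\int_G\eta=0$, and put $\phi=\eta*\eta^*$. For each summand $\pi\subset L^2(\Gamma\backslash G)$ define
\[
c_\pi=\sum_f|(\pi(\eta)f)(g)|^2\ge0,
\]
where $f$ runs over an orthonormal basis of $\pi$. The constants are annihilated by $\eta$. So for $n\in\mathcal N$ and $\fn=n\cO$, the pretrace formula reads
\begin{equation}\label{pretrace}
\sum_\pi c_\pi\tau_\pi(\fn)=(\Nm\fn)^{-1/2}\sum_{\mu\in\mathcal U}S(\mu n),\qquad S(n)=\sum_{\gamma\in\cO_B(n)}\phi(g^{-1}\gamma g).
\end{equation}
Since $\eta$ is smooth, $\sum_\pi c_\pi C(\pi)^A<\infty$ for every $A$.

\begin{proposition}\label{p:moment}
For every $\epsilon>0$ there is an integer $k$ such that
\[
\sum_\pi\kappa(\pi,\pi)\,c_\pi^2\ll\lambda^{2+\epsilon}\|\eta\|_{(k)}^4.
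\]
\end{proposition}

By homogeneity and Lemma \ref{l:adm}, it suffices to prove the bound $\lambda^{2+\epsilon}$ when $\|\phi\|_{(k)}\le1$.

Let $\A$ be the adele ring of $E$. We now let $\omega$ denote the Weil representation of $\SL_2(\A)$ attached to $(B,\det)$ and the standard character of $E\backslash\A$. Let $\Phi$ be the product of three factors:
\begin{itemize}
\item the function $\gamma\mapsto\Phi_0(g^{-1}\gamma g)$ at the complex place, with $\Phi_0$ as in \eqref{Phi0} and $\chi_0=1$ on a sufficiently large fixed annulus;
\item the Gaussian $\exp(-2\pi\det\gamma)$ at each real place;
\item the characteristic function of the closure of $1+\fq\cO_B$ at the finite places.
\end{itemize}
By Poisson summation, the theta series
\[
\Theta(h)=\sum_{\gamma\in B}\omega(h)\Phi(\gamma)
\]
is a function on $\SL_2(E)\backslash\SL_2(\A)$. We give this space its invariant probability measure. The term $\gamma=0$ vanishes identically by Proposition \ref{p:osc}. Below, $\mathbf m(y)$ with $y>0$ is placed at the complex place only. Proposition \ref{p:moment} follows from the next two lemmas.

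\subsection{The geometric side}

\begin{lemma}\label{l:upper}
The function $\Theta$ vanishes at infinity, and $\|\Theta\|_2^2\ll\lambda^{2+\epsilon}$.
\end{lemma}

\begin{proof}
By reduction theory, there is a fixed compact set $\Omega=\Omega_0\times\Omega'\subset\SL_2(\A)$, with $\Omega_0\subset\SL(2,\C)$, such that
\begin{equation}\label{siegel}
\|\Theta\|_2^2\ll\int_1^\infty\int_\Omega\int_{E\backslash\A}|\Theta(\mathbf n(x)\mathbf m(y)h)|^2\,dx\,dh\,\frac{dy}{y^5}.
\end{equation}
To see this, integrate over a Siegel domain in Iwasawa coordinates, and average the result over right translates by a compact neighborhood of the identity.

For $h\in\Omega$, the components of $\omega(h)\Phi$ away from the complex place restrict $\gamma$ to a fixed lattice $\Lambda$, and are $O_A((1+|\gamma|_\R)^{-A})$. With the notation of Section \ref{s:count}, put
\[
Q(\gamma)=1+ry(|a|+|d|)+y(|b|+|c|)+|\gamma|_\R.
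\]
By \eqref{pointwise}, the term of $\Theta(\mathbf n(x)\mathbf m(y)h)$ indexed by $\gamma$ is $\ll y^4\lambda Q(\gamma)^{-A}$. For nonzero $\gamma\in\Lambda$, the norm of $\det\gamma$ from $E$ to $\mathbb Q$ is $\gg1$, and hence
\begin{equation}\label{liouville}
|ad-bc|\gg(1+|\gamma|_\R)^{-O(1)}.
\end{equation}
This forces $y\ll\lambda^{1/2}Q(\gamma)^{O(1)}$. Also, the number of $\gamma$ with $Q(\gamma)\le Q_0$ is at most $(\lambda Q_0)^{O(1)}$.

Put $Z=\lambda^\epsilon$, with $\epsilon$ small, and take $A$ large in terms of $\epsilon$. The terms with $Q(\gamma)>Z$ then contribute $O((\lambda y)^{-1})$, and the remaining terms occur only for $y\le\lambda$. In particular, $\Theta$ vanishes at infinity.

Divide the remaining $\gamma\neq0$ into $O(\log\lambda)$ sets $\Lambda_Y$ according to the condition
\[
Y\le1+y\max(|a|,|d|)<2Y,\qquad Y\text{ dyadic},\quad1\le Y\ll Z\lambda^{1/2}.
\]
If $\Lambda_Y$ is nonempty, then $Y/y\gg Z^{-O(1)}$ by \eqref{liouville}. For $\gamma\in\Lambda_Y$, let $\nu(\gamma)$ be the number of elements of $\Lambda_Y$ with the same determinant. Since $\Lambda_Y\subset\Lambda(\max(2Y/y,Z),Z,Z)$, Proposition \ref{p:count}(c) gives
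\[
\sum_{\gamma\in\Lambda_Y}\nu(\gamma)\ll(Y/y)^4Z^{O(1)}.
\]
We use \eqref{pointwise} if $Y=1$ and \eqref{meansquare} if $Y\ge2$. In both cases, for $\gamma\in\Lambda_Y$,
\[
\int_{\Omega_0}|\omega(h)\Phi_0(yg^{-1}\gamma g)|^2\,dh\ll\lambda^2Y^{-4}Z^2.
\]
Now apply Parseval's identity in $x$, and then Cauchy--Schwarz to the terms with a given determinant. The contribution of $\Lambda_Y$ to the two inner integrals of \eqref{siegel} is
\[
\ll y^8\sum_{\gamma\in\Lambda_Y}\nu(\gamma)\int_{\Omega_0}|\omega(h)\Phi_0(yg^{-1}\gamma g)|^2\,dh\ll y^4\lambda^2Z^{O(1)}.
\]
Combining the dyadic ranges and integrating against $dy/y^5$ over $[1,\lambda]$ costs only a power of $\log\lambda$.
\end{proof}

\subsection{The spectral side}

\begin{lemma}
We have $\sum_\pi\kappa(\pi,\pi)c_\pi^2\ll\|\Theta\|_2^2$.
\end{lemma}

\begin{proof}
We keep $\lambda$ fixed and let $y\to0$. By strong approximation and the Howe--Moore theorem, $\SL(2,\C)$ is mixing on $\SL_2(E)\backslash\SL_2(\A)$. Expanding horospheres therefore equidistribute. As $\Theta$ is continuous and vanishes at infinity,
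\[
\|\Theta\|_2^2=\lim_{y\to0}P(y),\qquad P(y)=\int_{E\backslash\A}|\Theta(\mathbf n(x)\mathbf m(y))|^2\,dx.
\]
By Parseval's identity,
\[
P(y)=\frac{y^8}{\lambda^4}\sum_{n\in\mathcal N}|\chi_0(y^2n/\lambda)|^2\,|S(n)|^2\prod_{v\text{ real}}e^{-4\pi n_v}.
\]
Put $N=\lambda^2y^{-4}$, so that $y^8\lambda^{-4}=N^{-2}$. Let $n$ be a balanced generator of an ideal $\fn\in\cI$ with $N\le\Nm\fn\le2N$, and let $\mu\in\mathcal U$. Then $|y^2\mu n/\lambda|\asymp1$, so the weight of $|S(\mu n)|^2$ in the sum is $\gg1$. By Cauchy--Schwarz and \eqref{pretrace},
\[
P(y)\gg\frac1N\sum_{\fn\in\cI}V(\Nm\fn/N)\Big|\sum_\pi c_\pi\tau_\pi(\fn)\Big|^2.
\]
By Lemma \ref{l:RS} and dominated convergence, the right side tends to $\sum_{\pi,\pi'}c_\pi c_{\pi'}\kappa(\pi,\pi')$. All the terms are nonnegative, and we keep those with $\pi=\pi'$.
\end{proof}

\subsection{Proofs of Theorems \ref{t:lift} and \ref{t:L4}}

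\begin{proof}[Proof of Theorem \ref{t:lift}]
Let $k_0$ be the integer supplied by Proposition \ref{p:moment}, and put $\sigma=\lambda^{-\epsilon/(k_0+8)}$. Choose an integer $I$, depending only on $\epsilon$, with $\sigma^I\le\lambda^{-4}$. We take $k=I+4$ and assume that $\|F\|_{C^k}\le1$.

Fix $\chi_1\in C_c^\infty(\C^3)$ with integral $1$ and vanishing moments of orders $1,\dots,I-1$. Define an admissible function $\eta_0$ by requiring that, in the coordinates $\iota$,
\[
\eta_0(g')\,dg'=|u|^{-i\lambda}\sigma^{-6}\chi_1\big((u-1,\xi,\zeta)/\sigma\big)\,du\,d\xi\,d\zeta.
\]
By Lemma \ref{l:action} and Taylor's formula, $\pi_j(\eta_0)v_F=v_F+v_{F'}$, where $F'$ is supported in a fixed disc and $\|F'\|_{C^4}\ll\sigma^I$. Differentiating Lemma \ref{l:action} shows that each element of the Lie algebra costs one derivative of $F'$ and a factor $O(\lambda)$. Sobolev's inequality on the six-dimensional manifold $\Gamma\backslash G$ now gives $\|\psi_j^{F'}\|_\infty\ll\lambda^4\sigma^I\le1$.

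Put $\eta=\lambda^{-2}\mathcal C\eta_0$. Then $\int\eta=0$ and $\pi_j(\eta)=\lambda^{-2}(1+\lambda_j^2)\pi_j(\eta_0)$. By Lemma \ref{l:adm}, $\|\eta\|_{(k_0)}\ll\sigma^{-k_0-8}=\lambda^\epsilon$. Since $\|v_F\|\ll1$, Cauchy--Schwarz gives
\[
|\psi_j^F(g)|^2\ll1+|(\pi_j(\eta)\psi_j^F)(g)|^2\ll1+c_{\pi_j}.
\]
There are $O(\lambda^2)$ indices $j$ in the window, and $\kappa(\pi_j,\pi_j)\gg\lambda^{-\epsilon}$ by Lemma \ref{l:RS}. Squaring, summing over $j$ and applying Proposition \ref{p:moment} proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:L4}]
Let $k$ be as in Theorem \ref{t:lift}. Apply Proposition \ref{p:dec} and \eqref{fourier} with $k+3$ in place of $k$. This gives
\[
\|\psi_j\|_4\ll\lambda^\epsilon\sum_{m\in\mathbb Z[i]}(1+|m|)^{-k-3}\|\psi_j^{F_m}\|_4.
\]
Integrating Theorem \ref{t:lift} over $\Gamma\backslash G$ gives $\sum_j\|\psi_j^{F_m}\|_4^4\ll\lambda^{2+\epsilon}(1+|m|)^{4k}$. The theorem follows from Minkowski's inequality in $\ell^4$.
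\end{proof}

\section{Kakeya--Nikodym norms}\label{s:KN}
In this section $\psi$ has spectral parameter $\lambda$. Fix a large constant $C$. For $0<\theta\le1$, let $\cB_\theta\subset G$ be the image of the set of matrices in $\SL(2,\C)$ with $|a|,|d|\le C$ and $|b|,|c|\le C\theta$.

\subsection{Amplification in phase space}

\begin{proposition}\label{p:amp}
Let $f\in L^2(\Gamma\backslash G)$ be a unit eigenvector of all the $T_\fn$. Then, uniformly in $f$ and $g\in G$,
\[
\int_{g\cB_\theta}|f|^2\ll_\epsilon\theta^{4/3-\epsilon}.
\]
\end{proposition}

\begin{proof}
We may assume that $g$ lies in a fixed compact set and that $\theta$ is small. Put $\mathcal S=g\cB_\theta$ and $m=\int_{\mathcal S}|f|^2$. Let $f_1(x)=\sum_{\gamma\in\Gamma}(f1_{\mathcal S})(\gamma x)$, so that $\langle f,f_1\rangle=m$. Unfolding and Cauchy--Schwarz give
\begin{equation}\label{returns}
|\langle T_\fn f_1,f_1\rangle|\le(\Nm\fn)^{-1/2}\mathcal R(\fn)\,m,\qquad\mathcal R(\fn)=\#\{\gamma\in\Gamma_\fn:\gamma\mathcal S\cap\mathcal S\ne\varnothing\}.
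\end{equation}
If $\gamma$ is counted by $\mathcal R(\fn)$, then $g^{-1}\gamma g\in\cB_\theta\cB_\theta^{-1}$. Represent $\gamma$ by an element of $\cO_B(\mu n)$, with $n$ balanced and $\mu\in\mathcal U$. When $\Nm\fn\le Y^4$, the matrix $g^{-1}\gamma g$ has diagonal entries $O(Y)$ and off-diagonal entries $O(\theta Y)$, and $|\gamma|_\R\ll1$. When $\fn=\mathfrak l^2$ with $\mathfrak l\in\cI$, we may take $n$ to be a square. Parts (a) and (b) of Proposition \ref{p:count} therefore give, for $L\ge1$,
\begin{equation}\label{sums}
\sum_{\Nm\fn\le4L^2}\mathcal R(\fn)\ll L^2(1+\theta^4L^2),\qquad\sum_{\Nm\mathfrak l\le4L^2}\mathcal R(\mathfrak l^2)\ll L^{2+\epsilon}(1+\theta^4L^4).
\end{equation}

We use the amplifier of \cite{IS}. For large $L$ there are $\gg L/\log L$ primes $\fp\in\cI$ with $L<\Nm\fp\le2L$. By \eqref{hecke}, there are $e\in\{1,2\}$ and a set $\mathcal P$, containing at least half of these primes, such that the eigenvalue of $T_{\fp^e}$ on $f$ has modulus at least $1/2$ for all $\fp\in\mathcal P$. Let $T=\sum_{\fp\in\mathcal P}\pm T_{\fp^e}$, where the signs are those of the eigenvalues. Then
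\[
(\#\mathcal P)^2m^2\ll|\langle f,Tf_1\rangle|^2\le\langle T^2f_1,f_1\rangle.
\]
Expand $T^2$ by \eqref{hecke}. The identity has coefficient $\#\mathcal P$. Every other term has bounded coefficient, and is either $T_\fn$ with $L^2<\Nm\fn\le4L^2$ or $T_{\mathfrak l^2}$ with $L^2<\Nm\mathfrak l\le4L^2$. By \eqref{returns} and \eqref{sums},
\[
m\ll L^{-2+\epsilon}\big(L+L(1+\theta^4L^2)+(1+\theta^4L^4)\big)\ll L^\epsilon\big(L^{-1}+\theta^4L^2\big).
\]
We choose $L=\theta^{-4/3}$.
\end{proof}

Define $W=\sum_{m\in\mathbb Z[i]}(1+|m|)^{-3}|\psi^{F_m}|^2$. Each $\psi^{F_m}$ is a Hecke eigenfunction of norm $O(1)$, so
\begin{equation}\label{Wmass}
\int_{g\cB_\theta}W\ll\theta^{4/3-\epsilon}.
\end{equation}
By \eqref{fourier} and Cauchy--Schwarz, every $F$ supported in $|w|\le C_0$ satisfies
\begin{equation}\label{Wdom}
|\psi^F(g)|^2\ll\|F\|_{C^3}^2\,W(g).
\end{equation}

\subsection{Passage to the manifold}

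\begin{lemma}\label{l:local}
For all $g\in G$ and $0\le t\le1$,
\[
r^{-3}\int_{d(x,go)\le r}|\psi(x)|^2\,dx\ll\int_KW(gka(t))\,dk.
\]
\end{lemma}

\begin{proof}
Identify the traceless Hermitian matrices with Euclidean 3-space, so that $H=\mathrm{diag}(1/2,-1/2)$ is a unit vector, and put $H_k=kHk^{-1}$. Fix a nonzero $F\ge0$ supported in the unit disc. The average of $v_F$ over $K$ is a constant $\asymp r$. So, with $c\asymp1$,
\[
\psi(g\exp(rY))=\frac cr\int_K\psi^F(g\exp(rY)k)\,dk.
\]
For $|Y|\le2$ write
\[
g\exp(rY)k=gka(t)\cdot a(-t)\exp(rk^{-1}Yk)=gka(t)\cdot\iota(u,\xi,\zeta).
\]
The coordinates $(u,\xi,\zeta)$ lie in a fixed compact set and are uniformly smooth in $Y$. Moreover $\log|u|=-t+r\langle Y,H_k\rangle+r^2\beta_0$, with $\beta_0$ uniformly smooth. If $C_0$ is large enough, Lemma \ref{l:action} and \eqref{Wdom} give
\[
\psi(g\exp(rY))=\frac1r\int_Ke^{i\langle Y,H_k\rangle/r}A_k(Y)\,dk,
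\]
where the $Y$-derivatives of $A_k$ of order at most $3$ are $\ll W(gka(t))^{1/2}$.

Square this identity, multiply by a smooth cutoff supported in $|Y|<2$, and integrate by parts three times in $Y$. We obtain
\[
\int_{|Y|\le1}|\psi(g\exp(rY))|^2\,dY\ll\frac1{r^2}\iint_{K\times K}\frac{W(gka(t))^{1/2}\,W(gk'a(t))^{1/2}}{(1+|H_k-H_{k'}|/r)^3}\,dk\,dk'.
\]
The vector $H_{k'}$ is uniformly distributed on the unit sphere, so $\int_K(1+|H_k-H_{k'}|/r)^{-3}dk'\ll r^2$. Schur's test completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:KN}]
Lift $\ell$ to a segment $g_0\ell_0\subset\mathbb H^3$, where $\ell_0=\{a(s)o:|s|\le1/2\}$. Integrate Lemma \ref{l:local} over the points of $g_0\cT_{2\rho}(\ell_0)$ and over $t\in[0,1]$. Since $\rho\ge r$, this gives
\begin{equation}\label{time}
\int_{\cT_\rho(\ell)}|\psi|^2\ll\int_GW(g_0g)\,\mathbf t(g)\,dg,\qquad\mathbf t(g)=\big|\{t\in[-1,0]:ga(t)o\in\cT_{2\rho}(\ell_0)\}\big|.
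\end{equation}
The function $\mathbf t$ is supported in a fixed compact set. Represent an element $g$ of this set by $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL(2,\C)$, and put $\theta(g)=\max(|ac|,|bd|)$.

In the upper half-space model, the point $ga(t)o=(z,y)$ satisfies
\[
z/y=a\bar c\,e^t+b\bar d\,e^{-t},
\]
and its distance from the vertical axis is $\operatorname{arcsinh}|z/y|$. The times counted by $\mathbf t(g)$ therefore satisfy $|a\bar c\,e^{2t}+b\bar d|\ll\rho$. Suppose that such a time exists and that $\theta(g)/\rho$ is large. Then $|ac|\asymp\theta(g)$, and these times lie in an interval of length $O(\rho/\theta(g))$. Hence in all cases
\[
\mathbf t(g)\ll\min(1,\rho/\theta(g)).
\]

Since $ad-bc=1$, either $|ad|\ge1/2$ or $|bc|\ge1/2$. In the first case $|b|,|c|\ll\theta(g)$, and in the second $|a|,|d|\ll\theta(g)$. Let $w_0$ be the Weyl element. If $C$ is large enough, the elements of $\operatorname{supp}\mathbf t$ with $\min(1,\theta(g))\le\theta$ thus lie in $\cB_\theta\cup w_0\cB_\theta$. By \eqref{Wmass} and \eqref{time},
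\[
\int_{\cT_\rho(\ell)}|\psi|^2\ll\sum_{\substack{\rho\le\theta\le1\\\theta\text{ dyadic}}}\frac\rho\theta\,\theta^{4/3-\epsilon}\ll\rho.\qedhere
\]
\end{proof}

\end{document}
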